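\documentclass[a4paper]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Stab}{\operatorname{Stab}}
\begin{document}
\title{Translation-like actions, subshifts, and a group of intermediate growth with asymptotic dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely generated torsion group that has intermediate growth and asymptotic dimension one. Neither the grid $\Z^2$ nor the binary tree admits an injective Lipschitz map into this group, and every finitely presented group with a translation-like action on it is virtually cyclic. The group is residually finite and has decidable word problem. Moreover, each of its nonempty subshifts of finite type has a finite orbit. Its subshifts of finite type thus attain only the zero Medvedev degree, whereas its effective subshifts attain all $\Pi_1^0$ degrees.
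\end{abstract}

\section{Introduction}

\subsection{Translation-like actions beyond $\Z$}

A free right action $\ast$ of a group $H$ on a finitely generated group $G$ is \textit{translation-like} when each map $g\mapsto g\ast h$ moves points a bounded distance in the word metric. Whyte introduced these actions as geometric substitutes for subgroups, and showed that a nonabelian free group acts in this way on every nonamenable group \cite{whyte}. Seward showed that $\Z$ acts in this way on every infinite finitely generated group \cite{seward}. Carrasco-Vargas extended Seward's theorem to locally finite graphs, and made it effective for groups with decidable word problem \cite{cv}.

It is natural to ask what must be present, besides lines, in a group that is not virtually cyclic. A map between graphs of bounded degree is \textit{regular} if it is Lipschitz and its fibers have bounded cardinality \cite{bst}. Orbit maps of translation-like actions by finitely generated groups are examples \cite{jiang}. The following alternative belongs to a circle of questions of Benjamini and Schramm, for which we refer to \cite{benjamini,bst}.

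\begin{question}\label{q:alternative}
Let $G$ be a finitely generated group that is not virtually cyclic. Is there a regular map into $G$ from $\Z^2$ or from the infinite binary tree?
\end{question}

The answer is positive in all the classical cases. A group of superlinear polynomial growth contains $\Z^2$. A nonamenable group contains a tree, by Whyte's theorem, and so does an elementary amenable group of exponential growth \cite{chou}. Grigorchuk's groups of intermediate growth \cite{grigorchuk} have no room for a tree, but they contain direct products of infinite finitely generated groups, and hence grids. This is how percolation was shown to have a phase transition on them \cite{mp}. Each of the two objects can be missing: for instance, the lamplighter group has a tree and no grid (see \cite{cohen,jiang}). We prove that both can be missing at once.

\begin{theorem}\label{thm:alternative}
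There is a finitely generated group $G$ of superpolynomial growth with the following properties.
\begin{enumerate}
\item There is no regular map into $G$ from $\Z^2$ or from the infinite binary tree.
\item Every finitely presented group that has a translation-like action on $G$ is virtually cyclic.
\end{enumerate}
\end{theorem}

\subsection{Growth and asymptotic dimension}

Subexponential growth excludes the tree, and asymptotic dimension one excludes the grid. Our main result is that these two conditions do not force a group to be virtually cyclic.

\begin{theorem}\label{thm:main}
There is an infinite torsion group $G$, generated by three involutions, that has intermediate growth and asymptotic dimension one. It is residually finite and has decidable word problem.
\end{theorem}

We are not aware of an earlier group of intermediate growth whose asymptotic dimension is finite. The first Grigorchuk group has infinite asymptotic dimension \cite{smith}, because of the direct products that it contains. In contrast, no subgroup of our group is a direct product of two infinite finitely generated groups, since such a subgroup would contain a grid.

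The group $G$ is a limit of groups acting on chains of finite graphs. Two operations are applied in turns, and each preserves any prescribed finite set of relations. The first arranges the chains so that few paths travel far along them, which makes the growth rate small. The second replaces the links of the chains by new ones. A vertex of a new link is a vertex of an old chain $Y$, together with a list of the vertices of another old chain $X$ that it has ``met''. To cross the link, one has to meet every vertex of $X$. Thus the words that avoid one given vertex of $X$ represent only finitely many group elements, and this bounds the dimension at one scale.

The first operation is an adaptation of the method of traverses of Nekrashevych \cite{nek} and of Bartholdi, Nekrashevych and Zheng \cite{bnz}. The idea of modifying a group of small growth while keeping a large ball goes back to \cite{grigorchuk}; see also \cite{be,ss}. The second operation is the new ingredient.

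\subsection{Medvedev degrees of subshifts of finite type}

Translation-like actions by $\Z$ were used in \cite{cv} to prove that effective subshifts attain all $\Pi_1^0$ Medvedev degrees, on every infinite finitely generated group with decidable word problem. To transfer subshifts of finite type in the same way, one needs the acting group to be finitely presented \cite{jeandel}. By Theorem \ref{thm:alternative}, only virtually cyclic groups are available for $G$. The next result shows that this is more than a limitation of the method.

\begin{theorem}\label{thm:sft}
The group $G$ in Theorems \ref{thm:alternative} and \ref{thm:main} can be chosen so that its domino problem is decidable, and every nonempty subshift of finite type on $G$ has a finite orbit. In particular, all these subshifts have Medvedev degree zero.
\end{theorem}

Thus the conjectures on the domino problem \cite{bs}, on weak aperiodicity \cite{cp}, and on Medvedev degrees \cite{bc} fail even among torsion groups of intermediate growth. This should be compared with the first Grigorchuk group, which has a strongly aperiodic subshift of finite type \cite{barbieri}.

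\subsection*{Paper structure}

Section \ref{sec:prelim} contains our conventions. The two operations are developed in Sections \ref{sec:growth} and \ref{sec:dimension}. Section \ref{sec:tilings} contains a lemma on tilings, whose purpose is Theorem \ref{thm:sft}. In Section \ref{sec:limit} we construct $G$ and prove the three theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groups and growth}

We fix $S=\{a,b,c\}$ and $\F=\langle a,b,c\mid a^2,b^2,c^2\rangle$. A \textit{word} is an element of $S^*$, unless another alphabet is specified. The groups that we construct are quotients of $\F$, with the left-invariant word metric given by $S$. Maps between these quotients respect $S$. We write $H\otimes H'$ for the image of $\F$ in $H\times H'$. Two quotients \textit{agree up to $R$} if the same words of length at most $R$ are trivial in both.

If $\gamma_H(n)$ is the cardinality of the ball of radius $n$ in $H$, we put
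\[
\omega(H)=\lim_n\tfrac1n\log\gamma_H(n)=\inf_n\tfrac1n\log\gamma_H(n).
\]
This number does not increase under quotients, and $\omega(H\otimes\Phi)=\omega(H)$ when $\Phi$ is finite. A group with $\omega(H)=0$ has \textit{subexponential growth}, and is amenable. Its growth is \textit{intermediate} if it is also superpolynomial.

\subsection{Asymptotic dimension}

All colorings in this paper use two colors. Given a coloring of a metric space, an \textit{$R$-chain} is a finite sequence of points of the same color in which consecutive points are at distance at most $R$. The classes of points connected by $R$-chains are the \textit{$R$-components}. A connected graph of bounded degree has \textit{asymptotic dimension at most one} if, for every $R$, it has a coloring whose $R$-components have bounded cardinality. If the graph is infinite, its asymptotic dimension is then exactly one.

\begin{lemma}[\cite{bst}]\label{lem:regular}
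Let $f$ be a regular map between connected graphs of bounded degree. If its target has asymptotic dimension at most one, then so does its source.
\end{lemma}

\begin{proof}
Let $L$ be a Lipschitz constant for $f$, and pull back a coloring with bounded $LR$-components. Each $R$-component is mapped into one $LR$-component, with bounded fibers.
\end{proof}

\subsection{Graphs and tilings}

From now on a \textit{graph} is a set with a right action of $\F$, and it is \textit{connected} if the action is transitive. Fix a word $w=s_1\dots s_n$. A \textit{path} is a sequence of vertices $(z_i)$, indexed by an interval of \textit{times} in $\{0,\dots,n\}$, such that $z_i=z_{i-1}s_i$. We say that the path reads $s_i$ at $z_{i-1}$. Since the generators act by bijections, two paths that coincide at one time coincide whenever both are defined.

A \textit{tiling rule} $\T$ consists of a finite set $A$ and sets $A_s\subset A^2$, for $s\in S$. A \textit{tiling} of a graph $Z$ is a map $\lambda\colon Z\to A$ with $(\lambda(z),\lambda(zs))\in A_s$ for all $z$ and $s$. The tilings of a quotient $H$ of $\F$ form a subshift of finite type, on which $H$ acts by left translations. Up to conjugacy, every subshift of finite type on $H$ has this form. The \textit{domino problem} of $H$ is to decide, given $\T$, whether $H$ has a tiling.

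\section{Assemblies and their growth}\label{sec:growth}

In this section we associate to a pair of finite graphs a sequence of infinite groups whose growth rates tend to zero.

\subsection{Kits and assemblies}

A \textit{port} of a graph is a designated vertex that is fixed by $b$ and $c$. A \textit{segment} is a finite connected graph with two distinct ports, called left and right. A \textit{cap} is a finite connected graph with one port.

There are three \textit{connectors}, namely the nonempty subsets of $\{b,c\}$. We write them as $b$, $c$ and $bc$. To \textit{join} two ports by a connector $e$ is to change the action so that the generators in $e$ exchange these two vertices. Joining segments in a row gives a segment, whose ports are the two unused ones.

\begin{definition}
A kit is a pair $(P,C)$, where $P$ is a segment, $C$ is a cap, and $|C|$ is coprime to $6|P|$.
\end{definition}

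The \textit{blocks} $B_k$ of a kit are the following segments. The block $B_0$ consists of two copies of $P$ whose right ports are joined by $b$. The block $B_{k+1}$ consists of six copies of $B_k$ in a row, joined by the connectors
\[
b,\quad c,\quad bc,\quad c,\quad b.
\]
Each $B_k$ has an automorphism that exchanges its ports. These ports are at distance at least $6^k$, and $|B_k|=2\cdot6^k|P|$.

\begin{definition}
A $k$-assembly is a graph obtained from finitely many copies of $B_k$ and $C$, called its pieces, by joining some disjoint pairs of ports. The group $E_k=E_k(P,C)$ is the quotient of $\F$ by the elements that act trivially on every $k$-assembly.
\end{definition}

Every $(k+1)$-assembly is a $k$-assembly, so $E_{k+1}$ is a quotient of $E_k$. The group $E_k$ is residually finite by definition. It is infinite, because it acts transitively on $B_K$ for all $K\geq k$. A path of length $n$ visits at most $n+1$ pieces, so a word of length $n$ only needs to be tested on finitely many assemblies. Hence the word problem of $E_k$ is decidable, uniformly in the kit and in $k$.

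\subsection{Traverses}

Let $B$ be a segment and $w$ a word. A \textit{traverse} of $B$ is a pair of times $i<j$ such that the path which is at the left port at time $i$ is at the right port at time $j$, and visits neither port in between. We denote the number of traverses by $\tau(B,w)$.

The first and last letters read in a traverse are $a$, so traverses are not affected when the ports of $B$ are joined to other ports. For a block, the same pairs of times describe the crossings from right to left.

\begin{lemma}\label{lem:traverses}
For every word $w$ we have $\tau(B_k,w)\leq(2/3)^k|w|$.
\end{lemma}

\begin{proof}
A traverse is determined by its starting time, which proves the case $k=0$. Let $B=B_k$, and let $B^e$ be the segment made of two copies of $B$ joined by $e$. Folding gives an equivariant map $B^e\to B$, which sends both ports of $B^e$ to the left port of $B$.

A traverse of $B^e$ starting at time $i$ is mapped to a path that leaves the left port, visits the right port, and ends at its first return to the left port. In particular, a traverse of $B$ starts at time $i$. Let $N_b$ and $N_c$ be the numbers of times that this path reads $b$ and $c$ at the right port. They depend on $i$ and not on $e$. The path in $B^e$ changes copy an odd number of times, and this number is $N_b$, $N_c$ or $N_b+N_c$ according to $e$. These three numbers cannot all be odd. Therefore
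\[
\textstyle\sum_e\tau(B^e,w)\leq2\,\tau(B,w).
\]

For each $e$, the block $B_{k+1}$ contains a copy of $B^e$, and every traverse of $B_{k+1}$ contains a traverse of this copy. The smaller traverse determines the larger one, by extending its path in both directions until the ports are reached. Hence $\tau(B_{k+1},w)\leq\min_e\tau(B^e,w)\leq\frac23\tau(B,w)$.
\end{proof}

\begin{lemma}\label{lem:finite}
The words $w$ with $\tau(B_k,w)=0$ represent finitely many elements of $E_k$. A bound on their number can be computed from the kit and $k$.
\end{lemma}

\begin{proof}
A path that crosses no block stays in its initial piece and the pieces joined to it. Thus the element represented by such a word is determined by its action on the finitely many assemblies with at most three pieces.
\end{proof}

\begin{lemma}\label{lem:torsion}
If $(2/3)^k|w|<1$, then $w$ has finite order in $E_k$.
\end{lemma}

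\begin{proof}
Suppose that some power $w^m$ has a traverse of $B_k$. Shifting it in time, we find at least $l+1$ traverses for $w^{m+l}$. For large $l$ this contradicts Lemma \ref{lem:traverses}. Thus Lemma \ref{lem:finite} applies to all powers of $w$.
\end{proof}

\begin{proposition}\label{prop:growth}
For every kit, $\omega(E_k)$ tends to $0$ as $k\to\infty$.
\end{proposition}

\begin{proof}
Fix $k$, and put $\theta=(2/3)^k$ and $z=2|B_k|+|C|$. A \textit{junction} is one of the following seven graphs: a single copy of $B_k$, or a copy of $B_k$ whose right port is joined by some connector to a cap or to the left port of a second copy. Its \textit{inner} ports are the right port of the first copy, and the left port of the second copy if there is one. The other ports of these copies are \textit{outer}. There are ten inner ports altogether, and each junction has at most $z$ vertices.

Let $w$ be a word of length $n$. To each traverse $(i,j)$ of $B_k$ and each inner port we associate a path in the corresponding junction, called a \textit{leg}. It starts at this port at time $j$. It stops at the first time $j'\geq j$ at which it is at an inner port and a traverse starts, or at time $n$ if there is no such $j'$. In particular, a leg never visits an outer port.

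Two different legs in one junction never occupy the same vertex at the same time. Otherwise the earlier leg would contain the starting point of the later one. It would then contain the crossing that ends at this point, and this crossing begins at an outer port. Consequently, the legs in each junction have total duration at most $zn$. Different traverses are disjoint in the same sense, so their total duration is also at most $zn$.

We now define the \textit{record} of $w$. Its first part lists $22$ nonnegative integers for each traverse, in order of starting time. These are the time elapsed since the previous traverse started (or since time $0$), the duration of the traverse, and the duration and the number of the final vertex of each of its ten legs. By Lemma \ref{lem:traverses} this list has at most $22\theta n$ entries. Their sum is at most $n+zn+7zn+10zn\leq19zn$.

The second part has one entry for each vertex of each assembly with at most three pieces. It gives the time and vertex at which the path starting there at time $0$ first completes a crossing of a block. If there is no crossing, it gives the final vertex. For fixed $k$, the number of possibilities for this part is polynomial in $n$.

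The record determines the action of $w$ on every $k$-assembly. Indeed, until it completes its first crossing, a path stays in its initial piece and the pieces joined to it, so it is described by the second part. After that it alternates between legs and crossings, which are described by the first part.

Put $l=\lceil22\theta n\rceil$. There are at most $(l+1)\binom{19zn+l}{l}$ possibilities for the first part. Using $\binom{N}{l}\leq(\mathrm{e}N/l)^l$, we obtain
\[
\omega(E_k)\leq22\,\theta\,\bigl(1+\log(1+z/\theta)\bigr).
\]
Since $z=O(6^k)$, the right side is $O(k(2/3)^k)$.
\end{proof}

\section{Dimension one at a given scale}\label{sec:dimension}

This section is devoted to the following statement, which is the central step in the construction.

\begin{proposition}\label{prop:step}
Given a kit $(P,C)$ and integers $k\geq0$ and $R\geq1$, one can compute a kit $(P',C')$, a $k$-assembly $D$ of $(P,C)$, a coloring of $\F$, and an integer $M$, with the following properties.
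\begin{enumerate}
\item Every word of length at most $R$ that is trivial in $E_k(P,C)$ is trivial in $E_0(P',C')$.
\item The color of an element depends only on its action on $D$.
\item The image in $E_0(P',C')$ of each $R$-component has at most $M$ elements.
\end{enumerate}
\end{proposition}

Choose $K\geq\max(k,1)$ with $6^K>2R$. Let $Y$ be the block $B_K$, with left port $q$. Let $X$ be a second copy of $B_K$, with left port $p$, whose right port is joined by $b$ to the cap $C$. Both $X$ and $Y$ are $k$-assemblies. Their balls of radius $R$ around $p$ and $q$ are isomorphic, so
\begin{equation}\label{eq:parallel}
pw=p\iff qw=q\qquad\text{whenever }|w|\leq R.
\end{equation}

For long words the situation is the opposite. By the definition of a kit, $|X|=|Y|+|C|$ is coprime to $|Y|$. The size of every orbit in $X\times Y$ is divisible by both numbers, so there is only one orbit. Hence the stabilizer $\Stab(q)\leq\F$ is transitive on $X$.

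\subsection{Histories}

Let $\Lambda$ be the free product of copies of $\Z/2\Z$ indexed by $X$. Its elements are the \textit{reduced} words on the alphabet $X$, that is, those without two equal consecutive letters. The group $\F$ acts on $\Lambda$ by renaming letters, and we write this action as $u\mapsto u^g$.

Let $w=s_1\dots s_n$, and identify the vertices of $X$ and $Y$ with the paths that start at them at time $0$. We say that $y\in Y$ \textit{meets} $x\in X$ at time $i$ if $s_{i+1}=b$, and at time $i$ the two paths are at $q$ and $p$, respectively. Each time that $y$ reads $b$ at $q$, it meets exactly one $x$.

The \textit{history} $h(y,w)\in\Lambda$ is the product, in order of time, of the vertices met by $y$. From \eqref{eq:parallel} we obtain the following fact.

\begin{lemma}\label{lem:short}
During a subword of length at most $R$, the vertex $y$ meets at most one vertex of $X$, possibly several times. If it meets $x$, then it does so each time that $x$ reads $b$ at $p$ during this subword.
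\end{lemma}

Let $\M$ be a set with right actions of $\Lambda$ and of $\F$, written $\mu u$ and $\mu^g$, such that $(\mu u)^g=\mu^gu^g$. We make $Y\times\M$ into a graph by
\[
(y,\mu)s=\begin{cases}(q,(\mu p)^b)&\text{if }y=q\text{ and }s=b,\\(ys,\mu^s)&\text{otherwise.}\end{cases}
\]
The generator $b$ acts as an involution because it fixes $p$ and $q$. By induction on the length of $w$,
\begin{equation}\label{eq:history}
(y,\mu)w=\bigl(yw,(\mu\,h(y,w))^w\bigr).
\end{equation}

Call a word on the alphabet $X$ \textit{full} if it contains every letter.

\begin{lemma}\label{lem:full}
There is a word $g$ that fixes $q$, acts trivially on $X$, and such that the reduced word $h(q,g)$ is a concatenation of five full words.
\end{lemma}

\begin{proof}
Take $\M=\Lambda$ in \eqref{eq:history}. We obtain an action of $\Stab(q)$ on $\Lambda$, given by $u\mapsto(u\,h(q,g))^g$. Consider the tree with vertex set $\Lambda$ that has an edge labeled $x$ between $u$ and $xu$. The element $g$ acts on this tree by an automorphism, which takes edges labeled $x$ to edges labeled $xg$.

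The generator $b$ inverts the edge $\{1,p\}$. Let $\mathcal E$ be the orbit of this edge. Every edge in $\mathcal E$ is inverted by a conjugate of $b$ in $\Stab(q)$. Every label occurs in $\mathcal E$, because $\Stab(q)$ is transitive on $X$.

Let $\varepsilon\in\mathcal E$, and choose a different edge in $\mathcal E$. The product of inversions of these two edges is a translation whose axis contains $\varepsilon$. Some positive power of it acts trivially on $X$. Large positive and negative powers of the latter move any given finite subtree to one side of $\varepsilon$ and to the other. Thus each side of $\varepsilon$ contains edges of $\mathcal E$ with every label. It also contains a vertex $h(q,g)$, where $g\in\Stab(q)$ acts trivially on $X$.

We can therefore choose a finite sequence of edges in $\mathcal E$, each separated from $1$ by the previous one, whose labels run through $X$ five times. Choose a vertex $h(q,g)$ as above beyond the last edge. The labels along the geodesic from this vertex to $1$ spell the reduced word $h(q,g)$.
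\end{proof}

\subsection{The new kit}

Fix $g$ as in Lemma \ref{lem:full}; it can be found by a search. Let $h_0$ be obtained from $h(q,g)$ by deleting its first letter if it is $p$, and likewise its last letter. Then $ph_0p$ is reduced. Cutting inside the third full word, we write
\[
ph_0p=u\,m\,v^{-1}
\]
without cancellation, where $m$ is a letter. The words $u$ and $v$ begin with $p$, and they remain full when their first letter is deleted.

Let $\M$ be the finite set of all pairs $(0,u')$ and $(1,v')$, where $u'$ is a nonempty prefix of some $u^f$, and $v'$ is a nonempty prefix of some $v^f$, with $f\in\F$. The group $\F$ acts on $\M$ by renaming. A letter $x\in X$ acts on $\M$ as follows.
\begin{enumerate}
\item It exchanges $(i,u')$ and $(i,u'x)$ whenever both lie in $\M$. Here the product is taken in $\Lambda$.
\item It exchanges $(0,u^f)$ and $(1,v^f)$ whenever $x=mf$.
\item It fixes all other elements.
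\end{enumerate}
Since $u$ and $v$ are full, each of $u^f$ and $v^f$ determines the action of $f$ on $X$. Thus the second rule is unambiguous. It does not conflict with the first, because $m$ is not the last letter of $u$ or $v$. So each letter acts as an involution, compatibly with renaming, and we have a graph $Y\times\M$.

The letter $p$ fixes $(0,p)$ and $(1,p)$, because the empty prefix was excluded. Hence the vertices
\[
o_0=(q,(0,p)),\qquad o_1=(q,(1,p))
\]
are fixed by $b$ and $c$. The word $h_0$ takes $(0,p)$ first to $(0,u)$, then to $(1,v)$, and finally to $(1,p)$. By \eqref{eq:history} we have $o_0g=o_1$. We let $P_0$ be the connected component of these vertices, regarded as a segment with left port $o_0$ and right port $o_1$.

If $|w|\leq R$, then $h(q,w)$ is a power of $p$ by \eqref{eq:parallel}. Therefore
\begin{equation}\label{eq:near}
o_iw=(qw,(i,pw))\qquad\text{whenever }|w|\leq R.
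\end{equation}
In particular, the ball of radius $R$ around $o_i$ is isomorphic to the one around $q$ in $Y$, and it does not contain $o_{1-i}$.

Since $P_0$ maps equivariantly onto $Y$, its size is a multiple of $|Y|$. Let $P'$ be the segment consisting of $P_0$ followed by some copies of $Y$, joined in a row by $b$. We choose the number of copies so that $|P'|/|Y|\equiv1\pmod{|X|}$. Let $C'$ be the cap $X$, with port $p$. As $|X|$ is coprime to $|Y|$ and $6$ divides $|Y|$, the pair $(P',C')$ is a kit.

\begin{proof}[Proof of Proposition \ref{prop:step}]
We begin with the first item. Let $w$ be a word of length at most $R$ that is trivial in $E_k(P,C)$. It acts trivially on $X$ and $Y$. It also acts trivially on the assembly made of two copies of $Y$ joined at $q$ by $b$, so every $y\in Y$ reads $b$ at $q$ an even number of times. Lemma \ref{lem:short} gives $h(y,w)=1$. By \eqref{eq:history}, the word $w$ acts trivially on $P_0$.

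Every $0$-assembly of $(P',C')$ is obtained by joining ports of copies of $P_0$, $X$ and $Y$. Consider a path that reads $w$ in such a graph. If it visits none of these ports, then it is a path in one of the copies, so it is closed. Otherwise it stays within distance $R$ of a port. All the ports of $P_0$, $X$ and $Y$ have isomorphic balls of radius $R$, containing no other port. So the path can be identified with a path in $Y$, or in two copies of $Y$ joined at $q$ by a connector. These graphs are $k$-assemblies of $(P,C)$, and the path is again closed.

Next, let $D$ consist of two copies of $X$ joined at $p$ by $b$. Fix $d\in D$, and color $f\in\F$ according to the copy of $X$ that contains $df$. The second item holds by definition.

For the third item, consider an $R$-chain
\[
f,\quad fw_1,\quad fw_1w_2,\quad\dots,\quad fw_1\cdots w_l,\qquad |w_i|\leq R,
\]
and put $w=w_1\cdots w_l$. We claim that $w$ has no traverse of $P_0$.

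Let $x$ be the image of $df$ under the folding map $D\to X$. A path in $D$ changes copy exactly when its image reads $b$ at $p$. Since the chain has one color, $x$ reads $b$ at $p$ an even number of times during each $w_i$.

Suppose that $w$ has a traverse of $P_0$. Extend its path in $P_0$ to the whole word $w$, and let $(y,\mu)$ be the initial vertex. Let $h_i\in\Lambda$ be the contribution of the subword $w_i$ to $h(y,w)$, and put $\mu_i=\mu h_1\cdots h_i$. By Lemma \ref{lem:short} and the previous paragraph, each $h_i$ is either trivial or a single letter different from $x$.

By \eqref{eq:history}, the second coordinate of the path after $w_1\cdots w_i$ is a renaming of $\mu_i$. The path visits $o_0$ and later $o_1$. Applying \eqref{eq:near} just before the first visit and just after the second, we find $i<j$ and letters $x',x''$ with
\[
\mu_i=(0,x'),\qquad\mu_j=(1,x'').
\]
However, starting from $(0,x')$ and using only letters different from $x$, one reaches only pairs $(0,u')$ in which $x$ does not occur after the first position. No renaming of $u$ has this property, so the second rule never applies. This contradiction proves the claim.

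A traverse of the block of level $0$ of $(P',C')$ contains a traverse of $P_0$, so $w$ has none. Every element in the $R$-component of $f$ has the form $fw$ for such a word $w$. Lemma \ref{lem:finite} now provides the bound $M$.
\end{proof}

\section{Tilings of finite graphs}\label{sec:tilings}

Here we show that, in an amenable group, a coloring with bounded components allows us to cut a tiling into patches and rearrange them into a finite graph. The use of linear equations for this purpose is familiar from the case of free groups \cite{bowen,piantadosi}.

\begin{lemma}\label{lem:tiling}
Let $H$ be an amenable quotient of $\F$, and let $R\geq2$. Suppose that $H$ has a coloring whose $2R$-components have bounded cardinality, and a tiling by a rule $\T$. Then $\T$ tiles a nonempty finite graph $Z$ on which every word of length at most $R$ that is trivial in $H$ acts trivially.
\end{lemma}

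\begin{proof}
Call the colors black and white. A \textit{patch} is the $R$-neighborhood of a $2R$-component. This component is its \textit{core}, and the patch is given the color of its core. Patches of the same color are disjoint, and the core of a patch consists of its points of that color. An \textit{overlap} is a nonempty intersection of a black patch and a white patch. The overlaps in a patch are disjoint, and they cover the complement of its core.

The \textit{type} of an overlap is its class under left translation, taking into account the colors and tiles of its points. The type of a patch is defined in the same way, but it also includes the color of the patch and its family of overlaps. There are finitely many types. Let $n(t,\sigma)$ be the number of overlaps of type $\sigma$ in a patch of type $t$.

Count the patches of type $t$ contained in a F{\o}lner set, divide by the size of this set, and pass to a limit along a subsequence. We obtain numbers $r_t\geq0$, not all zero. Each overlap lies in exactly one patch of each color, so
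\[
\sum_{t\text{ black}}r_t\,n(t,\sigma)=\sum_{t\text{ white}}r_t\,n(t,\sigma)\qquad\text{for every }\sigma.
\]
This homogeneous system has integer coefficients. It therefore has a nonzero solution in nonnegative integers, which we again call $(r_t)$.

Take $r_t$ disjoint copies of a patch of type $t$, for every $t$. For every $\sigma$, match the overlaps of type $\sigma$ in black copies with those in white copies. Identify matched overlaps by left translations that preserve colors and tiles. Let $Z$ be the resulting set, with the tiles that it inherits. Every point of $Z$ has exactly one representative $f$ in the core of a copy. For $s\in S$ the point $fs$ lies in the same copy, and we define $[f]s=[fs]$.

This formula holds whenever $f$ and $fs$ lie in one copy, even if $f$ is not in its core. Indeed, in $H$ such a point $f$ lies in the core of a patch of the other color, and that patch contains $fs$. So $f$ and $fs$ lie in the same overlap. They are identified with points $f'$ and $f's$ of another copy, where $f'$ is in the core.

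A path of length at most $R$ that starts in a core stays in the corresponding patch. Hence every word of length at most $R$ that is trivial in $H$ acts trivially on $Z$. This includes the words $s^2$, so $Z$ is a graph. Each of its edges comes from an edge of $H$ with the same tiles, so $Z$ is tiled by $\T$.
\end{proof}

\section{The construction of the group}\label{sec:limit}

We now combine the preceding sections and pass to a limit.

\subsection{The approximating groups}

Let $\T_1,\T_2,\dots$ be an effective enumeration of all tiling rules. We shall compute kits $(P_n,C_n)$, integers $k_n$, increasing integers $R_n$, and finite quotients $\Phi_n$ of $\F$, for $n\geq1$. We put
\[
H_n=E_{k_n}(P_n,C_n)\otimes\Phi_n.
\]
Each $H_n$ is infinite and residually finite, and has decidable word problem. We shall ensure that $\Phi_{n+1}$ maps onto $\Phi_n$, and that $H_{n+1}$ agrees with $H_n$ up to $R_n$.

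Let $P_1$ consist of two ports exchanged by $a$, and let $C_1$ be a single vertex. Let $k_1=0$, let $R_1=2$, and let $\Phi_1$ be trivial. Stage $n+1$ is obtained from stage $n$ in three steps.

\medskip\noindent\textit{Step 1: dimension.}
Apply Proposition \ref{prop:step} to $(P_n,C_n)$, with $k=k_n$ and $R=2R_n$. This gives the kit $(P_{n+1},C_{n+1})$, a graph $D$, a coloring, and a bound $M$. Choose a finite quotient $\Phi$ of $H_n$ that maps onto $\Phi_n$, acts on $D$, and agrees with $H_n$ up to $R_n$. It is obtained from $\Phi_n$ and finitely many assemblies. Put
\[
L_k=E_k(P_{n+1},C_{n+1})\otimes\Phi,
\]
and let $L_\infty$ be the direct limit of the quotients $L_0\to L_1\to\cdots$. All these groups map onto $\Phi$ and agree with $H_n$ up to $R_n$. The coloring descends to each of them. Since chains lift to $\F$, its $2R_n$-components have at most $M|\Phi|$ elements.

\medskip\noindent\textit{Step 2: tilings.}
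At least one of the following statements is true.
\begin{enumerate}
\item[(A)] The rule $\T_n$ tiles a nonempty finite graph $Z$ on which every word of length at most $R_n$ that is trivial in $H_n$ acts trivially.
\item[(B)] For some finite $k$, the rule $\T_n$ does not tile $L_k$.
\end{enumerate}
Indeed, $\omega(L_\infty)=0$ by Proposition \ref{prop:growth}, so $L_\infty$ is amenable. If $\T_n$ tiles $L_\infty$, then Lemma \ref{lem:tiling} gives (A). Otherwise, by compactness, some finite ball in $L_\infty$ has no tiling. The same ball occurs in $L_k$ for large $k$, which gives (B).

Both statements have finite witnesses. We search for them in parallel, and follow the case for which a witness appears first. In case (A), let $\Phi_{n+1}$ be the image of $\F$ in $\Phi\times\operatorname{Sym}(Z)$. In case (B), let $\Phi_{n+1}=\Phi$ and require $k_{n+1}\geq k$. Tilings lift from quotients, so in this case $\T_n$ will not tile $H_{n+1}$.

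In both cases $H_{n+1}$ will agree with $H_n$ up to $R_n$. Moreover, its $2R_n$-components will have at most $M'=M|\Phi_{n+1}|$ elements.

\medskip\noindent\textit{Step 3: growth and torsion.}
By Proposition \ref{prop:growth}, a search finds an admissible $k_{n+1}$ and a radius $\rho\geq1$ such that
\[
(2/3)^{k_{n+1}}\,n<1\qquad\text{and}\qquad\gamma_{H_{n+1}}(\rho)\leq2^{\rho/n}.
\]
By Lemma \ref{lem:torsion}, every word of length at most $n$ has finite order in $H_{n+1}$. Choose $R_{n+1}>R_n$ so large that:
\begin{enumerate}
\item[(i)] $R_{n+1}\geq2\rho$;
\item[(ii)] every word of length at most $n$ has a positive power of length at most $R_{n+1}$ that is trivial in $H_{n+1}$;
\item[(iii)] $R_{n+1}\geq4R_nM'$;
\item[(iv)] in case (B), some ball in $H_{n+1}$ of radius at most $(R_{n+1}-1)/2$ has no tiling by $\T_n$.
\end{enumerate}

\subsection{Proofs of the main results}

Let $G$ be the quotient of $\F$ by the elements that are trivial in $H_n$ for all large $n$. Then $G$ agrees with $H_n$ up to $R_n$, and it maps onto every $\Phi_n$.

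\begin{proof}[Proof of Theorem \ref{thm:main}]
Every ball of $G$ is also a ball of an infinite group $H_n$, so $G$ is infinite. A word of length at most $R_n$ is trivial in $G$ if and only if it is trivial in the finite group $\Phi_{n+1}$. Since the construction is effective, $G$ is residually finite and has decidable word problem.

By (ii), the group $G$ is torsion. By (i), we have $\omega(G)\leq(\log2)/n$ for every $n$, so its growth is subexponential. An infinite finitely generated torsion group is not virtually nilpotent. By Gromov's theorem \cite{gromov}, the growth of $G$ is intermediate.

It remains to bound the dimension. The coloring from Step 1 descends to $G$, because $G$ maps onto $\Phi_{n+1}$. Suppose that one of its $2R_n$-components in $G$ has more than $M'$ elements. Then there are $M'+1$ distinct elements $fw$ that can be reached from one element $f$ by $2R_n$-chains with at most $M'$ steps. Here each word $w$ has length at most $2R_nM'$. The same words describe chains in $H_{n+1}$, so two of them are equal in $H_{n+1}$. By (iii) they are equal in $G$, a contradiction. Since $R_n\to\infty$, the group $G$ has asymptotic dimension one.
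\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alternative}]
A regular map from the binary tree would force $G$ to have exponential growth. A regular map from $\Z^2$ would contradict Lemma \ref{lem:regular}, as $\Z^2$ has asymptotic dimension two.

Let $\ast$ be a translation-like action on $G$ by a finitely presented group $H$. The map $h\mapsto1_G\ast h$ is injective and Lipschitz. Therefore $H$ has subexponential growth and, by Lemma \ref{lem:regular}, asymptotic dimension at most one. A finitely presented group of asymptotic dimension at most one is virtually free \cite{fw,gentimis}. Having subexponential growth, $H$ is virtually cyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sft}]
Suppose that case (A) was followed for $\T_n$. Then $G$ acts on $Z$ through $\Phi_{n+1}$. Given a tiling $\lambda$ of $Z$ and a vertex $z$, the map $f\mapsto\lambda(zf)$ is a tiling of $G$ with finite orbit. If case (B) was followed, then $\T_n$ does not tile $G$, by (iv).

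Thus every nonempty subshift of finite type has a finite orbit, and running the construction decides the domino problem. A configuration with finite orbit is computable, so a subshift that contains one has Medvedev degree zero.
\end{proof}

The bounds $M'$ grow very quickly with the scale. We do not know whether this can be avoided. Recall that the Assouad--Nagata dimension is the variant of asymptotic dimension in which components must have diameter at most linear in the scale.

\begin{question}
Is there a group of intermediate growth with finite Assouad--Nagata dimension?
\end{question}

By the second item of Theorem \ref{thm:alternative}, the group $G$ is not finitely presented. Our method therefore says nothing about the following case.

\begin{question}
Does Question \ref{q:alternative} have a positive answer for finitely presented groups?
\end{question}

\end{document}
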